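\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\ai}{\mathfrak a}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Products of nearest-neighbour unitary matrices]
{Airy universality for truncated products of nearest-neighbour random unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the product of $t$ independent unitary matrices made of $2\times2$ diagonal blocks, arranged as a brick wall. The blocks carry uniform phases, and the law of their moduli is arbitrary. We prove that the largest singular values of a truncation of the product, taken at distance of order $t^{3/4}$ from the diagonal, converge on the logarithmic scale to the Airy point process. The only exception is the trivial case in which every block is diagonal or antidiagonal. It follows that a matrix element at this distance is asymptotically a complex Gaussian variable whose variance solves the stochastic heat equation. The proof is a comparison with one special law, which is related by a change of measure to products of truncated Haar unitary matrices.
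\end{abstract}
\maketitle

\section{Introduction}

In the solvable cases, singular values of products of random matrices obey the same laws as random tilings. Borodin, Gorin, and Strahov \cite{BGS} proved that products of truncated Haar unitary matrices are continuous limits of Schur processes, and hence of random plane partitions. Their explanation rests on the unitary invariance of the factors, and they suggest that the phenomenon should reach other classes of random matrices. One would like to know how much of it survives without the invariance.

Much has been learned since about dense factors. Akemann, Burda, and Kieburg \cite{ABK} and Liu, Wang, and Wang \cite{LWW} found the local statistics of long Ginibre products. For general invariant factors, Gorin and Sun \cite{GS} obtained the global fluctuations, and Ahn \cite{Ahn} proved universality at the edge. Hanin and Jiang \cite{HJ} treated the global law for factors with independent entries. In all these models each factor couples every coordinate to every other one.

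The present paper deals with the opposite extreme. Each factor couples a coordinate to just one neighbour, through a random $2\times2$ unitary block whose law does not depend on the size of the system. Our main result, Theorem \ref{MainTheorem}, says that the largest singular values of a suitable truncation of the product converge to the Airy point process for \emph{every} non-trivial law of the blocks with uniform phases. In particular, the largest one has Tracy--Widom fluctuations. We know of no earlier proof of random matrix edge statistics for a general class of unitary products with nearest-neighbour factors.

These products are standard in physics. They model directed waves in random media (Saul, Kardar, and Read \cite{SKR}), the chiral metal on the surface of a layered quantum Hall sample (Chalker and Dohmen \cite{CD}, Gruzberg, Read, and Sachdev \cite{GRS}), and random linear optical networks (Shou et al.\ \cite{Shou}). The squared singular values of a truncation are the transmission eigenvalues, and their sum is the conductance.

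The distance $t^{3/4}$ is familiar from random walks in space-time random environments. There the tail of the quenched distribution is described by the KPZ equation, see Barraquand and Le Doussal \cite{BLD} and Das, Drillick, and Parekh \cite{DDP}. Barraquand and Casini \cite{BC} proved such a limit for the Kipnis--Marchioro--Presutti model, and pointed out its relation to directed waves. These results concern one scalar field, which does not determine the law of the singular values. Corollary \ref{CorollaryWave} below is a one-point statement of this type for general blocks.

\medskip

The proof has two parts. For one Beta law of the blocks, the truncation reduces to a product of triangular matrices. A change of measure, in the spirit of Bougerol and Jeulin \cite{BJ}, relates it to a product of truncated Haar matrices, and the logarithms of the singular values form a Laguerre ensemble. This part is a short deduction from classical formulas.

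The main part is the comparison of a general law with the Beta law of the same mean. We do not match a second moment, so the blocks cannot simply be exchanged one at a time. We encode the singular values in matrix elements between Gaussian vectors, using the parametrization of Olshanski and Vershik \cite{OV}, and exchange long stretches of factors at once. The idea of a Lindeberg argument on coarse pieces comes from work on the stochastic heat flow by Caravenna, Sun, and Zygouras \cite{CSZ} and by Tsai \cite{Tsai}. Two estimates make it work here. The first is a moment bound which is sharp up to a constant at distance $t^{3/4}$. It follows the Nash--Davies scheme as in Fabes and Stroock \cite{FS}, with an error that lives only on collisions of particles. The second says that the variance of the law of a block is forgotten over a long stretch.

We prove nothing about distances $t^{\alpha}$ with $\alpha\ne3/4$, about the bulk of the spectrum, or about real orthogonal blocks.

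\medskip

Section \ref{Section2} states the results. Section \ref{Section3} treats the Beta law. Sections \ref{Section4} and \ref{Section5} contain the two estimates, Section \ref{Section6} carries out the comparison, and Section \ref{Section7} proves the main theorem.

\section{Notation and statement of results}\label{Section2}

\subsection{Products of nearest-neighbour unitary matrices}
We call the law of a random variable $\tau\in[0,1]$ \emph{admissible} if $\E\,\tau(1-\tau)>0$, and we set
$$
p=\E\,\tau\in(0,1),\qquad D=\frac{p}{1-p}.
$$
A \emph{gate} is a random matrix
\begin{equation}\label{gate}
\Theta\begin{pmatrix}\sqrt{1-\tau}&\sqrt\tau\\ \sqrt\tau&-\sqrt{1-\tau}\end{pmatrix}\Theta',
\end{equation}
where $\Theta,\Theta'$ are uniform diagonal unitary matrices and $\Theta,\Theta',\tau$ are independent. Every law on $U(2)$ which is invariant under left and right multiplication by diagonal unitaries has this form.

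For $s\in\Z$, the \emph{layer} $G_s$ is the block diagonal operator on $\ell^2(\Z)$ with a gate on each pair $\{x,x+1\}$, $x\equiv s-1 \pmod 2$. All gates are independent and identically distributed. Put
$$
U_{t,s}=G_tG_{t-1}\cdots G_{s+1},\qquad U_t=U_{t,0}.
$$
For $0\le r<t$ consider the truncation
$$
T_{t,r}=\bigl(U_t(y,x)\bigr)_{y>r,\;x\le0}.
$$
It has finitely many nonzero entries, because $U_t(y,x)=0$ for $|y-x|>t$. Let $\sigma_1\ge\sigma_2\ge\dots$ be its squared singular values.

\subsection{The reference law and the comparison}
The \emph{reference law} has density $D\tau^{D-1}$ on $[0,1]$. It is admissible and has mean $p$.

\begin{prop}\label{PropositionReference}
Let $m=\lceil(t+r)/2\rceil$ and $n=\lceil(t-r)/2\rceil$. For the reference law, $T_{t,r}$ has rank $n$, and the points $\lambda_k=-D\log\sigma_k$, $1\le k\le n$, have joint density proportional to
\begin{equation}\label{Laguerre}
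\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_{i=1}^n\lambda_i^{m-n}e^{-\lambda_i},\qquad\lambda_i>0.
\end{equation}
\end{prop}

We let $U_t$ act componentwise on functions $\Phi:\Z\to\C^M$, and write $\langle\Phi,\Psi\rangle=\sum_x\langle\Phi(x),\Psi(x)\rangle$.

\begin{prop}\label{PropositionComparison}
Let $U_t$ and $U_t'$ be built from two admissible laws with the same mean. For every $R>0$ and $M\ge1$ there is a constant $C$ with the following property. If $|v|\le Rt^{-1/4}$ and the finitely supported functions $\Phi,\Psi:\Z\to\C^M$ satisfy
\begin{equation}\label{mass}
e^{Dv^2t/2}\sum_xe^{vx}|\Phi(x)|^2\,\sum_ye^{-vy}|\Psi(y)|^2\le R\sqrt t,
\end{equation}
then
$$
\Bigl|\E\, e^{2i\re\langle U_t\Phi,\Psi\rangle}-\E\, e^{2i\re\langle U_t'\Phi,\Psi\rangle}\Bigr|\le Ct^{-1/14}.
$$
\end{prop}

\subsection{Universality of the largest singular values}
Let $\ai_1>\ai_2>\dots$ be the Airy point process, that is, the determinantal process with kernel $K_{\rm Ai}(x,y)=\int_0^\infty{\rm Ai}(x+u){\rm Ai}(y+u)\,du$. For $\kappa>0$ set
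$$
\gamma=\Bigl(\frac{\kappa^4}{2}\Bigr)^{1/3},\qquad
Z=\exp\Bigl(-\frac1D\Bigl(\frac{r^2}{2t}+\frac{r^4}{8t^3}\Bigr)\Bigr).
$$

\begin{thm}\label{MainTheorem}
Fix an admissible law. Let $t\to\infty$ and $r/t^{3/4}\to\kappa\in(0,\infty)$. Then, in the sense of finite-dimensional distributions,
$$
\Bigl(\frac{2t^3}{r^4}\Bigr)^{1/3}\Bigl(D\log\sigma_k+\frac{r^2}{2t}+\frac{r^4}{8t^3}\Bigr)\longrightarrow\ai_k,\qquad k=1,2,\dots.
$$
Jointly with this, $Z^{-1}\Tr T_{t,r}^*T_{t,r}\to\sum_ke^{\gamma\ai_k/D}$ in distribution.
\end{thm}

\begin{remark}
Admissibility is necessary. If $\tau\in\{0,1\}$ almost surely, then $U_t$ is a permutation matrix with phases, and every $\sigma_k$ equals $0$ or $1$.
\end{remark}

Let $\mathcal Z$ solve the stochastic heat equation $\partial_\vartheta\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\dot W$ with $\mathcal Z(0,\cdot)=\delta_0$, where $\dot W$ is space-time white noise.

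\begin{cor}\label{CorollaryWave}
Under the assumptions of Theorem \ref{MainTheorem}, with $\vartheta=\kappa^4/D^3$,
$$
\frac{Dt}{r\sqrt Z}\,U_t(r,0)\longrightarrow\zeta\sqrt{e^{\vartheta/24}\mathcal Z(\vartheta,0)}
$$
in distribution, where $\zeta$ is a standard complex Gaussian variable independent of $\mathcal Z$.
\end{cor}

\begin{example}
Take $\tau\equiv1/2$. This is a network of identical balanced beam splitters in which only the phases are random. Here $D=1$, and the reference gates are Haar distributed on $U(2)$.
\end{example}

\section{The reference law. Proof of Proposition \ref{PropositionReference}}\label{Section3}

\subsection{Reduction to triangular matrices}
A path that changes site at every gate is a straight line. Let the right-moving line $j$ start at site $2-2j$, and the left-moving line $i$ at site $2i-1$. They meet in a gate $(i,j)$ of layer $i+j-1$. At each time, label the coordinates by the lines through them. Then the gate $(i,j)$ is a unitary on the coordinates of its two lines, with diagonal entries of modulus $\sqrt{\tau_{ij}}$.

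The columns of $T_{t,r}$ are the lines $i\le0$ and $j\ge1$. Its rows are the lines $i>m$ and $j\le n$. The gates with $i\le0$ or $j\le0$ can be applied first, and they preserve the span of the column coordinates. The remaining gates with $i>m$ or $j>n$ can be applied last, and they preserve the span of the row coordinates. Neither group affects the singular values.

Apply the gates of the rectangle $1\le i\le m$, $1\le j\le n$ in the order of increasing $i$. The nonzero singular values of $T_{t,r}$ are then those of
$$
Y=L_m\cdots L_1.
$$
Here $L_i$ is the $n\times n$ truncation, to the right-moving lines, of the unitary matrix of size $n+1$ formed by the gates $(i,1),\dots,(i,n)$. After reversing the labels $j$, the matrix $L_i$ is upper triangular and $|L_i(j,j)|^2=\tau_{ij}$. In particular $Y$ is almost surely invertible.

\subsection{A change of measure}
Write $\triangle(x)=\prod_{i<j}(x_i-x_j)$. We use the Gelfand--Naimark formula, see \cite{KK}. Let $H$ be uniform among the positive definite matrices with eigenvalues $\sigma_1,\dots,\sigma_n$, and let $d_j$ be its leading principal minors, with $d_0=1$. Then
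\begin{equation}\label{GN}
\E\prod_{j=1}^n\Bigl(\frac{d_j}{d_{j-1}}\Bigr)^{\ell_j-n+j}
=\prod_{k=0}^{n-1}k!\cdot\frac{\det[\sigma_i^{\ell_j}]}{\triangle(\sigma)\triangle(\ell)},
\end{equation}
extended by continuity to coinciding $\ell_j$. For $H=Y^*Y$ we have $d_j/d_{j-1}=\prod_i\tau_{ij}$.

First give $\tau_{ij}$ the auxiliary density $(n-j+1)\tau^{n-j}$. We have $L_i^*L_i=1-ww^*$, where $1-\sum_{k\le j}|w_k|^2=\prod_{k\le j}\tau_{ik}$ and the phases of $w$ are independent and uniform. By stick breaking, $w$ is distributed as the first $n$ coordinates of a uniform unit vector in $\C^{n+1}$. So $L_i^*L_i$ has the same conjugation invariant law as for a truncated Haar matrix. If $H$ is invariant and independent of $L_i$, the polar decomposition shows that $L_i^*HL_i$ has the law of $(L_i^*L_i)^{1/2}H(L_i^*L_i)^{1/2}$, which is invariant. By induction $Y^*Y$ is invariant.

Take $\ell_j=\mu_j+n-j$ in \eqref{GN}, with $\mu$ a partition. For the Schur polynomials we get
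$$
\E\, s_\mu(\sigma)={\rm const}\cdot\triangle(\ell)\prod_j(\ell_j+1)^{-m}.
$$
By the Andr\'eief identity and $\int_0^1\sigma^\ell(-\log\sigma)^kd\sigma=k!(\ell+1)^{-k-1}$, the probability density on $(0,1)^n$ proportional to
\begin{equation}\label{auxiliary}
\triangle(\sigma)\triangle(\log\sigma)\prod_i(-\log\sigma_i)^{m-n}
\end{equation}
has the same Schur moments. Hence it is the density of the eigenvalues.

The density of the reference law with respect to the auxiliary one is proportional to $\prod_j(d_j/d_{j-1})^{D-1-n+j}$. By \eqref{GN} with all $\ell_j=D-1$, its conditional expectation given $\sigma$ is proportional to $\prod_i\sigma_i^{D-1}\cdot\triangle(\log\sigma)/\triangle(\sigma)$. Multiplying \eqref{auxiliary} by this factor gives \eqref{Laguerre}. \qed

\subsection{The edge}
Since $m-n=r$ is of smaller order than $n$, we include the asymptotic analysis.

\begin{lem}\label{LemmaEdge}
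Theorem \ref{MainTheorem} holds for the reference law.
\end{lem}

\begin{proof}
The ensemble \eqref{Laguerre} is determinantal with kernel
$$
\frac1{(2\pi i)^2}\oint\!\!\oint e^{-xz+yw}\Bigl(\frac zw\Bigr)^m\Bigl(\frac{w-1}{z-1}\Bigr)^n\frac{dz\,dw}{w-z},
$$
where $z$ and $w$ run over small circles around $1$ and $0$ respectively, see \cite{BBP,BP}. Put
$$
x_c=(\sqrt m-\sqrt n)^2,\quad z_c=\frac{\sqrt m}{\sqrt m-\sqrt n},\quad f(z)=-x_cz+m\log z-n\log(z-1).
$$
Then $x_c=\frac{r^2}{2t}+\frac{r^4}{8t^3}+o(1)$ and $z_c\asymp t^{1/4}$. Moreover $f'(z_c)=f''(z_c)=0$, $f'''(z_c)\to-2\gamma^3$, and $f^{(4)}\to0$ at bounded distance from $z_c$. After a conjugation, the points $\xi_k=x_c-\lambda_k$ have the kernel
$$
\mathcal K(\xi,\eta)=\frac1{(2\pi i)^2}\iint e^{f(z)-f(w)+\xi(z-z_c)-\eta(w-z_c)}\frac{dz\,dw}{w-z},\qquad\xi,\eta<x_c.
$$
Fix $b>0$. Take the circle $|z-1|=z_c-1-b$ and the line $w=z_c+b+i\theta$ as contours. The residue at $w=z$ is entire in $z$ and contributes nothing.

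On the circle, $\re f$ is a function of $\re z$ with derivative
$$
\frac m{|z|^2}-x_c\ge\frac m{(z_c-b)^2}-\frac m{z_c^2}\ge2ct^{1/4}.
$$
So for $\xi\ge-ct^{1/4}$ we have $|e^{f(z)-f(z_c)+\xi(z-z_c)}|\le Ce^{-b\xi-c'\theta^2}$, where $\theta$ is the arc length from $z_c-b$. On the line, $|w|/|w-1|$ is largest at $\theta=0$, and $m/n=z_c^2/(z_c-1)^2$. Hence
$$
\frac{d\re f}{d(\theta^2)}=\frac n{2|w|^2}\Bigl(\frac mn-\frac{|w|^2}{|w-1|^2}\Bigr)\ge\frac{c'z_c^2}{|w|^2},
$$
and $|e^{f(z_c)-f(w)}|\le C(1+\theta^2)^{-1}$.

Dominated convergence gives $\mathcal K(\xi,\eta)\to\gamma^{-1}K_{\rm Ai}(\xi/\gamma,\eta/\gamma)$. We also have $|\mathcal K(\xi,\eta)|\le Ce^{-b(\xi+\eta)}$ for $\xi,\eta\ge-ct^{1/4}$. With Hadamard's inequality this gives the joint convergence $\xi_k\to\gamma\ai_k$. Finally, for $2b<1/D$,
$$
\E\sum_{\xi_k<-L}e^{\xi_k/D}\le Ce^{-(1/D-2b)L}+ne^{-ct^{1/4}/D},
$$
which gives the convergence of the trace.
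\end{proof}

\section{Moments of matrix elements}\label{Section4}

From now on two admissible laws with mean $p$ are fixed. In this section each layer may use either of them. The notation $A\lesssim B$ means $A\le CB$, where $C$ depends only on these laws, on $R$ and $M$, and on the number $k$ of particles below.

\subsection{The particle chains}
Let $\Omega_k$ be the set of configurations $\eta=\delta_{x_1}+\dots+\delta_{x_k}$ of $k$ particles on $\Z$. It indexes the standard orthonormal basis of $\Sym^k\ell^2(\Z)$. Set
$$
P_s(\eta,\eta')=\E\bigl|(\Sym^kG_s)(\eta',\eta)\bigr|^2.
$$
This is a symmetric Markov kernel. Averaging over the phases between layers removes all cross terms, so
\begin{equation}\label{momentidentity}
\E|U_{s',s}(y,x)|^{2k}=(P_{s+1}\cdots P_{s'})(k\delta_x,k\delta_y).
\end{equation}
For $k=1$, the particle moves to the other site of its gate with probability $p$. In general $P_s$ is a product over gates. It preserves the \emph{cells} of layer $s$, which are the sets of configurations with prescribed numbers of particles in the gates. We need two more properties.

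First, for a gate $\{x,x+1\}$,
\begin{equation}\label{linear}
\sum_{\eta'}P_s(\eta,\eta')\,\eta'(x+1)=p\,\eta(x)+(1-p)\,\eta(x+1).
\end{equation}
Indeed, the mean occupation of a site $y$ in the state $(\Sym^kG_s)\eta$ is $\sum_z|G_s(y,z)|^2\eta(z)$.

Second, if all $j$ particles of a gate sit on one site, then $i$ of them move with probability $\binom ji\E\,\tau^i(1-\tau)^{j-i}>0$. So every cell contains a configuration from which all transitions within the cell have probability bounded below.

\subsection{Exponential tilting}
Let $\Lambda=\Lambda(v)$ be the largest eigenvalue of
$$
\begin{pmatrix}pe^v&1-p\\1-p&pe^{-v}\end{pmatrix},
$$
with positive eigenvector $(c_+,c_-)$, $c_+^2+c_-^2=2$. Then $c_\pm=1+O(v)$ and $\log\Lambda=Dv^2/2+O(v^4)$. Give the site $x$ at time $s$ the \emph{direction} $+$ if $x\equiv s\pmod2$, and $-$ otherwise. Using this sign, define
$$
h_s(x)=c_\pm\Lambda^{-s}e^{vx},\qquad h_s^*(x)=c_\pm\Lambda^se^{-vx}.
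$$
For $k=1$, the eigenvalue equation says that $P_sh_s=h_{s-1}$ and $P_sh^*_{s-1}=h^*_s$.

Extend $h_s$ and $h_s^*$ to $\Omega_k$ as products over particles. Put $\pi_s=h_sh_s^*\asymp1$ and
$$
\cP_su=\frac{P_s(h_su)}{h_{s-1}},\qquad\cP_s^*u=\frac{P_s(h^*_{s-1}u)}{h^*_s}.
$$
These operators are adjoint with respect to the weights $\pi_s$ and $\pi_{s-1}$. Reversing time and replacing $v$ by $-v$ exchanges them, so every estimate below holds for both.

Let $\chi_s(\eta)$ be the indicator that two particles share a gate of layer $s$. Then
\begin{equation}\label{almost}
\cP_s1=1+O(v^2)\chi_s,\qquad\cP_s^*1=1+O(v^2)\chi_s.
\end{equation}
To see this, factor over gates. A gate with one particle contributes exactly $1$. For any other gate write $h_s(x+1)=(1+\epsilon)h_s(x)$, where $\epsilon=O(v)$. Its contribution is the mean of $(1+\epsilon)^{\eta'(x+1)}$ divided by $(1+p\epsilon)^{\eta(x)}(1+(1-p)\epsilon)^{\eta(x+1)}$. The terms of first order cancel by \eqref{linear}.

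Write $\cP_{s,s'}=\cP_{s+1}\cdots\cP_{s'}$.

\begin{lem}\label{LemmaGradient}
For $k=1$, $|v|\le1$ and $N\ge0$,
$$
\sum_y\bigl|\cP_{s,s+N}(x+1,y)-\cP_{s,s+N}(x,y)\bigr|\lesssim(N+1)^{-1/2}.
$$
\end{lem}

\begin{proof}
The kernels are Markov. The directions $d_i=\pm1$ of the particle form a two-state chain with transition probabilities bounded below, and its steps are $(d_{i-1}+d_i)/2$. Given every second direction and the last one, the remaining directions are independent and uniformly non-degenerate. The conditional law of the endpoint is therefore unimodal on a coset of $2\Z$, with atoms $O((N+1)^{-1/2})$. So a shift of the starting point by $2$ costs $O((N+1)^{-1/2})$ in total variation.

For the starting points $x$ and $x+1$, run two independent copies until their directions agree. This takes a time with exponential tails. The positions then differ by an even number bounded by a multiple of that time, and the previous bound applies.
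\end{proof}

\subsection{An energy inequality}
All functions on $\Omega_k$ below are finitely supported. Let $\|u\|$ be the $\ell^2$ norm, and $\|u\|_{\pi_s}$ the equivalent norm with weight $\pi_s$. Let $\|\nabla u\|^2$ be the sum of $|u(\eta)-u(\eta')|^2$ over pairs that differ by one step of one particle. Let $\|u\|_*^2$ be the sum of $|u|^2$ over configurations with two particles at distance at most $3$.

Regard $u$ as a symmetric function on $\Z^k$. The last set is a finite union of hyperplanes $x_i-x_j={\rm const}$, so the one-dimensional trace inequality gives
\begin{equation}\label{trace}
\|u\|_*^2\lesssim L^{-1}\|u\|^2+L\|\nabla u\|^2,\qquad L\ge1.
\end{equation}
The same identification gives the Nash inequality
\begin{equation}\label{Nash}
\|u\|^{2+4/k}\lesssim\|\nabla u\|^2\,\|u\|_{\ell^1}^{4/k}.
\end{equation}

\begin{lem}\label{LemmaEnergy}
Let $\varepsilon\ge0$ and $A_s=(1+\varepsilon\chi_s)\cP_s$. If $\varepsilon'=\varepsilon+v^2$ is small enough, then
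\begin{equation}\label{energy}
\|A_{s-1}A_su\|_{\pi_{s-2}}^2\le(1+C\varepsilon'^2)\|u\|^2_{\pi_s}-c\|\nabla u\|^2.
\end{equation}
Moreover, $\|\cP_su-u\|\lesssim\|\nabla u\|+v^2\|u\|$.
\end{lem}

\begin{proof}
Let $\cO_s(u)$ be the sum, over the cells of layer $s$, of the squared oscillation of $u$ on the cell. Cells are connected and have bounded size. Each step of a particle stays in a cell of one of two consecutive layers. Hence $\|\nabla u\|^2\asymp\cO_s(u)+\cO_{s-1}(u)$.

By \eqref{almost}, the row $\eta$ of $A_s$ has mass $\mu(\eta)=1+O(\varepsilon')\chi_s(\eta)$. So $u'=A_su$ satisfies
\begin{equation}\label{onestep}
\|u'-u\|^2\lesssim\cO_s(u)+\varepsilon'^2\|u\|_*^2,
\end{equation}
which gives the last claim.

Next, $|u'(\eta)|^2=\mu(\eta)A_s|u|^2(\eta)-\mu(\eta)^2\Var_\eta u$, where the variance is taken under the normalized row. Sum this against $\pi_{s-1}$. For the first term use both parts of \eqref{almost}. For the second keep, in each cell, one row whose entries are bounded below. We obtain
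$$
\|u'\|^2_{\pi_{s-1}}\le\|u\|^2_{\pi_s}-c\,\cO_s(u)+C\varepsilon'\|\chi_su\|^2.
$$
Apply the same inequality to $u'$ in layer $s-1$. A particle moves by at most one site in a layer, so $\|\chi_{s-1}u'\|\lesssim\|u\|_*$. By \eqref{onestep},
$$
\|\nabla u\|^2\lesssim\cO_s(u)+\cO_{s-1}(u')+\varepsilon'^2\|u\|^2_*.
$$
Thus the left side of \eqref{energy} is at most $\|u\|_{\pi_s}^2-c\|\nabla u\|^2+C\varepsilon'\|u\|_*^2$. Now use \eqref{trace} with $L$ a small multiple of $1/\varepsilon'$.
\end{proof}

\subsection{The moment bound}

\begin{lem}\label{LemmaKernel}
If $N\ge1$ and $|v|\le RN^{-1/4}$, then $\cP_{s,s+N}(\eta,\eta')\lesssim N^{-k/2}$.
\end{lem}

\begin{proof}
We may assume that $N$ is large. It suffices to show that $N$ consecutive operators map $\ell^2$ to $\ell^\infty$ with norm $O(N^{-k/4})$. Indeed, one can then split the product in half and use the same bound for the adjoints.

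Let $u_0\ge0$, and let $u_i$ be its image after $i$ steps. For $1\le q\le2\log N$, Jensen's inequality and \eqref{almost} give $(\cP_su)^q\le(1+Cqv^2\chi_s)\cP_s(u^q)$ for $u\ge0$. By Lemma \ref{LemmaEnergy}, the sums $y_i=\sum\pi u_i^{2q}$, with the weight of the current time, satisfy
\begin{equation}\label{powers}
y_{i+2}\le(1+Cq^2v^4)y_i-c\|\nabla(u_i^q)\|^2.
\end{equation}

Let $q=2^j\ge2$ and $N_j=2\lfloor4^{-j}N\rfloor$, so that $q^2v^4N_j\lesssim1$. Consider $N_j$ steps starting from some $i_0$, two at a time, and put $B=\sum u_{i_0}^q$. By \eqref{powers} with $q/2$ in place of $q$, we have $\sum u_i^q\lesssim B$ throughout. Then \eqref{Nash} and \eqref{powers} give
$$
y_{i+2}\le(1+C/N_j)y_i-cB^{-4/k}y_i^{1+2/k}.
$$
Divide out the accumulated factors $1+C/N_j$, whose product is bounded. By convexity, $y_i^{-2/k}$ then grows by at least $c'B^{-4/k}$ in each double step. So $y_{i_0+N_j}\lesssim B^2N_j^{-k/2}$, that is,
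$$
\|u_{i_0+N_j}\|_{\ell^{2q}}\le\bigl(C2^{jk}N^{-k/2}\bigr)^{2^{-j-1}}\|u_{i_0}\|_{\ell^q}.
$$
Iterate for $j=1,\dots,J$, where $\log N\le2^J<2\log N$. This uses at most $N$ steps, and the spare steps are taken first, at a bounded cost in $\ell^2$. The product of the constants is $O(N^{-k(1-2^{-J})/4})=O(N^{-k/4})$, and the final norm dominates the $\ell^\infty$ norm.
\end{proof}

\begin{prop}\label{PropositionMoment}
Let $N=s'-s\ge1$, $|v|\le RN^{-1/4}$ and $\omega=(\log\Lambda)'(v)$. Then
$$
\frac{h_{s'}(y)}{h_s(x)}\,\bigl\||U_{s',s}(y,x)|^2\bigr\|_{L^4}\lesssim\frac1{\sqrt N}\exp\Bigl(-\frac{|y-x-\omega N|}{\sqrt N}\Bigr).
$$
\end{prop}

\begin{proof}
Apply \eqref{momentidentity} and Lemma \ref{LemmaKernel} with $k=4$ and the tilt $v'=v\pm N^{-1/2}$. The $L^4$ norm is at most $CN^{-1/2}\Lambda(v')^Ne^{-v'(y-x)}$. Now use $N\log\Lambda(v')=N\log\Lambda(v)\pm\omega\sqrt N+O(1)$ and choose the better sign.
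\end{proof}

\section{Two particles}\label{Section5}

In this section $k=2$, $N=s_1-s_0$ is large, and $|v|\le RN^{-1/4}$. Let $P_s$ and $P_s'$ be the kernels of the two laws, and write $(g,f)=\sum_\eta g(\eta)f(\eta)$.

\begin{prop}\label{PropositionTwo}
For all finitely supported $f,g:\Omega_2\to\C$,
$$
\bigl|\bigl(g,(P_{s_1}\cdots P_{s_0+1}-P'_{s_1}\cdots P'_{s_0+1})f\bigr)\bigr|\lesssim N^{-1/4}\,\|f/h^*_{s_0}\|\,\|g/h_{s_1}\|.
$$
\end{prop}

The two kernels differ only on the cells $\{2\delta_x,\delta_x+\delta_{x+1},2\delta_{x+1}\}$. There they are the means of
\begin{equation}\label{threebythree}
\begin{pmatrix}(1-\tau)^2&2\tau(1-\tau)&\tau^2\\2\tau(1-\tau)&(1-2\tau)^2&2\tau(1-\tau)\\\tau^2&2\tau(1-\tau)&(1-\tau)^2\end{pmatrix}.
\end{equation}
Put $Q_xf=f(2\delta_x)-2f(\delta_x+\delta_{x+1})+f(2\delta_{x+1})$. Since the two laws have the same mean,
\begin{equation}\label{rankone}
\bigl(g,(P_s-P_s')f\bigr)=(\E\,\tau^2-\E\,\tau'^2)\sum_xQ_xg\cdot Q_xf.
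\end{equation}
Here and in the next lemma $x$ runs over the left sites of the gates of layer $s$.

\begin{lem}\label{LemmaQ}
Suppose that all layers use the same law, and that $u_{s-1}=\cP_su_s$ for $s\le s_1$. Put $q_s=\sum_x|Q_x(h_su_s)|^2/h_s(\delta_x+\delta_{x+1})^2$. Then
$$
\sum_{s_0<s\le s_1}q_s\lesssim\|u_{s_1}\|^2,\qquad\sum_{s_0<s\le s_1-N/3}q_s\lesssim N^{-1/2}\|u_{s_1}\|^2.
$$
\end{lem}

\begin{proof}
Normalize $\|u_{s_1}\|=1$. Sum \eqref{energy} with $\varepsilon=0$ over even and over odd times, and then use \eqref{trace} with $L=\sqrt N$. For $s$ ranging over $(s_0,s_1]$ we get
\begin{equation}\label{apriori}
\max_s\|u_s\|\lesssim1,\qquad\sum_s\|\nabla u_s\|^2\lesssim1,\qquad\sum_s\|u_s\|_*^2\lesssim\sqrt N.
\end{equation}
Fix a gate $\{x,x+1\}$ of layer $s$. Let $a_-,a_0,a_+$ be the values of $u_s$ at $2\delta_x$, $\delta_x+\delta_{x+1}$, $2\delta_{x+1}$, and let $\rho=h_s(x+1)/h_s(x)$. Since $\rho+\rho^{-1}-2=O(v^2)$,
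\begin{equation}\label{Qbound}
\frac{|Q_x(h_su_s)|}{h_s(\delta_x+\delta_{x+1})}=|\rho^{-1}a_--2a_0+\rho a_+|\lesssim\max_\pm|a_\pm-a_0|+v^2|a_0|.
\end{equation}
With \eqref{apriori} and $v^4\lesssim1/N$, this proves the first bound.

For the second, let $\eta\pm1$ be the translate of $\eta$, and put
$$
u_s^\pm(\eta)=u_{s-1}(\eta\pm1)-u_s(\eta).
$$
The shifts $(s,x)\mapsto(s-1,x\pm1)$ preserve the brick wall and multiply $h$ by a constant. So $u^\pm$ solves the same equation as $u$. By Lemma \ref{LemmaEnergy}, $\|u_s^\pm\|\lesssim\|\nabla u_s\|+v^2\|u_s\|$. By \eqref{apriori}, there is $s^*\in[s_1-N/3,s_1]$ with $\|u_{s^*}^\pm\|^2\lesssim1/N$. The last bound in \eqref{apriori}, applied to $u^\pm$ started at $s^*$, gives
\begin{equation}\label{shifted}
\sum_{s_0<s\le s^*}\|u_s^\pm\|_*^2\lesssim N^{-1/2}.
\end{equation}

Now
$$
a_-+u_s^+(2\delta_x)=u_{s-1}(2\delta_{x+1}),\qquad a_++u_s^-(2\delta_{x+1})=u_{s-1}(2\delta_x).
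$$
By \eqref{almost} and \eqref{threebythree}, each right side is $1+O(v^2)$ times a convex combination of $a_-,a_0,a_+$. The weight of $a_0$ is bounded below, because $\E\,\tau(1-\tau)>0$. Subtracting $a_0$ from both equations, we find
$$
\max_\pm|a_\pm-a_0|\lesssim|u_s^+(2\delta_x)|+|u_s^-(2\delta_{x+1})|+v^2(|a_-|+|a_0|+|a_+|).
$$
Insert this into \eqref{Qbound}, and sum using \eqref{apriori} and \eqref{shifted}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropositionTwo}]
The difference equals $\sum_s(g_s,(P_s-P_s')f_{s-1})$, where $f_s=P_s\cdots P_{s_0+1}f$ and $g_s=P'_{s+1}\cdots P'_{s_1}g$. Lemma \ref{LemmaQ} applies to $g_s/h_s$, and its time reversal applies to $f_s/h_s^*$. For every $s$, at least one of $g_s$ and $f_{s-1}$ has evolved for $N/3$ steps or more. Split the sum accordingly, and use \eqref{rankone}, the Cauchy--Schwarz inequality, and $h_sh^*_{s-1}\asymp1$.
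\end{proof}

\section{Proof of Proposition \ref{PropositionComparison}}\label{Section6}

We may assume that $t$ is large. Divide the layers into $K=\lceil t^{1/7}\rceil$ consecutive stretches of nearly equal length $N\asymp t/K$, and change the law one stretch at a time. Condition \eqref{mass} is preserved by time reversal, which exchanges $\Phi$ with $\Psi$ and $v$ with $-v$. So it suffices to treat the $j$th stretch $(s_0,s_1]$ when $s_1\le2t/3$. The other layers keep fixed laws.

Put $\varphi_s=U_s\Phi$ and $\psi=U_{t,s_1}^*\Psi$, and define
$$
e_s(x)=h_s(x)|\varphi_s(x)|^2,\qquad\check e(y)=|\psi(y)|^2/h_{s_1}(y).
$$
The field $\psi$ is independent of all $\varphi_s$ with $s\le s_1$. Since $\Lambda^t\asymp e^{Dv^2t/2}$, we may rescale $\Phi$ and $\Psi$ by reciprocal constants so that
\begin{equation}\label{normalization}
\sum_xe_0(x)\lesssim1,\qquad\sum_y|\Psi(y)|^2/h_t(y)\lesssim\sqrt t.
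\end{equation}
Khintchine's inequality for the phases entering the first layer, followed by Minkowski's inequality, gives
$$
\bigl\||\varphi_s(y)|^2\bigr\|_{L^4}\lesssim\sum_x\bigl\||U_s(y,x)|^2\bigr\|_{L^4}|\Phi(x)|^2.
$$
The analogous bound holds for $\psi$. Proposition \ref{PropositionMoment} therefore yields
\begin{equation}\label{fields}
\sum_x\|e_s(x)\|_{L^4}^2\lesssim\frac1{\sqrt{s+1}},\qquad\sup_y\|\check e(y)\|_{L^4}\lesssim1,\qquad\sum_y\|\check e(y)\|_{L^4}^2\lesssim\sqrt t.
\end{equation}

\subsection{Averaging the phases}
The matrix element is $X=\sum_y\zeta_y$, where $\zeta_y=\langle\varphi_{s_1}(y),\psi(y)\rangle$. Put $S=\sum_y|\zeta_y|^2$. Averaging $e^{2i\re X}$ over the phases leaving layer $s_1$ gives $\prod_yJ_0(2|\zeta_y|)$, with $J_0$ the Bessel function. Since $|J_0|\le1$ and $|J_0(2z)-e^{-z^2}|\lesssim z^4$ for real $z$, we get from \eqref{fields}
\begin{equation}\label{Bessel}
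\bigl|\E\,e^{2i\re X}-\E\,e^{-S}\bigr|\lesssim\sum_y\E\,e_{s_1}(y)^2\;\E\,\check e(y)^2\lesssim s_1^{-1/2}.
\end{equation}

\subsection{Fluctuations of $S$}
Define the $M\times M$ matrices
$$
\varrho_s(x)=\varphi_s(x)\varphi_s(x)^*,\qquad W_s(x)=\sum_y\cP_{s,s_1}(x,y)\frac{\psi(y)\psi(y)^*}{h_{s_1}(y)}.
$$
Given the earlier layers, $\varrho_s$ has mean $P_s\varrho_{s-1}$. So, conditionally on $\psi$, the sums $S_s=\sum_xh_s(x)\Tr W_s(x)\varrho_s(x)$ form a martingale, and $S_{s_1}=S$. Its initial value $\bar S=S_{s_0}\ge0$ is the same for both laws of the stretch.

By unitarity, a gate $\{x,x+1\}$ preserves $\varrho(x)+\varrho(x+1)$. Its contribution to $S_s-S_{s-1}$ is therefore
$$
\Tr\Bigl[\bigl(h_s(x+1)W_s(x+1)-h_s(x)W_s(x)\bigr)\bigl(\varrho_s-P_s\varrho_{s-1}\bigr)(x+1)\Bigr].
$$
This is a martingale difference, bounded by a constant times
$$
\bigl(|W_s(x+1)-W_s(x)|+|v|\,|W_s(x)|\bigr)\bigl(e_{s-1}(x)+e_{s-1}(x+1)\bigr).
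$$
The two factors are independent. By Lemma \ref{LemmaGradient} and \eqref{fields},
\begin{equation}\label{W}
\|W_s(x)\|_{L^4}\lesssim1,\qquad\|W_s(x+1)-W_s(x)\|_{L^4}\lesssim(s_1-s+1)^{-1/2}.
\end{equation}
The inequalities of Burkholder and Minkowski now give
\begin{equation}\label{fluctuation}
\|S-\bar S\|_{L^4}^2\lesssim\sum_{s=s_0+1}^{s_1}\Bigl(\frac1{s_1-s+1}+v^2\Bigr)\frac1{\sqrt s}\lesssim\frac{\log t+v^2N}{\sqrt{s_1}}\lesssim\frac1{\sqrt{jK}}.
\end{equation}

\subsection{The conditional variance}
For a field $\varphi$ and $x<y$, put
$$
\varphi^\pm(\delta_x+\delta_y)=\frac{\varphi(x)\otimes\varphi(y)\pm\varphi(y)\otimes\varphi(x)}{\sqrt2}.
$$
Put also $\varphi^+(2\delta_x)=\varphi(x)\otimes\varphi(x)$ and $\varphi^-(2\delta_x)=0$. A layer acts on $\varphi^+$ by $\Sym^2G_s$ and on $\varphi^-$ by $\bigwedge^2G_s$. We have
$$
S^2=\sum_{\eta\in\Omega_2}c(\eta)\bigl|\langle\varphi_{s_1}^+(\eta),\psi^+(\eta)\rangle+\langle\varphi_{s_1}^-(\eta),\psi^-(\eta)\rangle\bigr|^2,
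$$
where $c(2\delta_x)=1$ and $c(\eta)=1/2$ otherwise.

Condition on $\varphi_{s_0}$ and $\psi$. Because of the phases, each of the four arrays $\E\,\varphi_s^\pm(\eta)\varphi_s^\pm(\eta)^*$ evolves by its own scalar kernel. When the particles are in different gates, this kernel is a product of one-particle probabilities. When they share a gate, it equals $1$ for the signs $(-,-)$ and $1-2p$ for mixed signs. So only the array with signs $(+,+)$, whose kernel is $P_s$, distinguishes the two laws.

Apply Proposition \ref{PropositionTwo} to the entries of $f=\varphi^+_{s_0}(\varphi^+_{s_0})^*$ and $g=c\,\psi^+(\psi^+)^*$. Here $\|f/h^*_{s_0}\|\lesssim\sum_xe_{s_0}(x)^2$ and $\|g/h_{s_1}\|\lesssim\sum_y\check e(y)^2$. Let $V$ and $V'$ be the conditional variances of $S$ under the two laws. For $j\ge2$, \eqref{fields} gives
\begin{equation}\label{variances}
\E|V-V'|\lesssim N^{-1/4}\sqrt{t/s_0}\lesssim N^{-1/4}\sqrt{K/j}.
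\end{equation}

\subsection{Summation}
Expand $e^{-S}$ around $\bar S$, recalling that $S,\bar S\ge0$. For $j=1$ we stop at first order. By \eqref{Bessel} and \eqref{fluctuation}, for either law,
\begin{equation}\label{first}
\bigl|\E\,e^{2i\re X}-\E\,e^{-\bar S}\bigr|\lesssim K^{-1/2}.
\end{equation}
For $j\ge2$ we use
$$
\E\,e^{-S}=\E\,e^{-\bar S}(1+V/2)+O\bigl(\E|S-\bar S|^3\bigr).
$$
By \eqref{Bessel}, \eqref{fluctuation} and \eqref{variances}, the total cost of all the changes is at most a constant times
$$
K^{-1/2}+\sum_{j=2}^K\Bigl(\frac1{\sqrt{jN}}+\frac1{(jK)^{3/4}}+\frac{\sqrt{K/j}}{N^{1/4}}\Bigr)\lesssim K^{-1/2}+\frac K{\sqrt t}+\frac{K^{5/4}}{t^{1/4}}\lesssim t^{-1/14}.
$$
This proves the proposition. \qed

\section{Proofs of Theorem \ref{MainTheorem} and Corollary \ref{CorollaryWave}}\label{Section7}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Let $\mathbb X$ be the set of pairs $\mathbf x=(x_1\ge x_2\ge\dots\ge0;\,\Sigma)$ with $\sum_kx_k\le\Sigma<\infty$, in the product topology. The sets $\{\Sigma\le L\}$ are compact, so $\mathbb X$ is locally compact. For $u>0$ put
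$$
F_u(\mathbf x)=e^{-u\Sigma}\prod_k\frac{e^{ux_k}}{1+ux_k}.
$$
These functions are continuous, since $x_k\le\Sigma/k$. They vanish at infinity, since $0<F_u\le(1+u\Sigma)^{-1}$. They separate points: $1/F_u$ is entire in $u$, its zeros determine the $x_k$, and its derivative at $0$ is $\Sigma$. By the Stone--Weierstrass theorem, their finite products span a dense subspace of $C_0(\mathbb X)$.

Let $\mathbf x_t$ be the point with $x_k=\sigma_k/Z$ and $\Sigma=\sum_kx_k$. By Lemma \ref{LemmaEdge}, under the reference law $\mathbf x_t$ converges in distribution to the point with $x_k=e^{\gamma\ai_k/D}$ and $\Sigma=\sum_kx_k$. Vague convergence to a probability measure implies weak convergence. So it suffices to show that $\E\prod_{l=1}^MF_{u_l}(\mathbf x_t)$ has the same limit under our law and under the reference law, for all $M$ and $u_1,\dots,u_M>0$.

Let $v=r/(Dt)$, and let $\xi^l_x,\tilde\xi^l_y$ be independent standard complex Gaussian variables. Define the components of $\Phi$ and $\Psi$ by
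\begin{equation}\label{sources}
\Phi^l(x)=\sqrt v\,\xi_x^l\,\mathbf 1_{-t\le x\le0},\qquad\Psi^l(y)=\sqrt{\frac{u_l}{vZ}}\,\tilde\xi_y^l\,\mathbf 1_{r<y\le r+t}.
\end{equation}
Integrating over $\tilde\xi$ and then over $\xi$ gives
\begin{equation}\label{determinants}
\E\,e^{2i\re\langle U_t\Phi,\Psi\rangle}=\E\prod_{l=1}^M\det\Bigl(1+\frac{u_l}ZT_{t,r}^*T_{t,r}\Bigr)^{-1}=\E\prod_{l=1}^MF_{u_l}(\mathbf x_t).
\end{equation}
The left side of \eqref{mass} has mean of order $v^{-2}e^{-r^2/(2Dt)}/Z\asymp\sqrt t$. So for large $R$ the hypotheses of Proposition \ref{PropositionComparison} hold with probability $1-O(1/R)$. Apply it conditionally on $\Phi$ and $\Psi$, and let $t\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorollaryWave}]
Take $M=1$. In \eqref{first} we have $\bar S=\sum_xe_0(x)W_0(x)$, and \eqref{W} gives $\E|W_0(x)-W_0(0)|\lesssim|x|N^{-1/2}$. Suppose that $\Phi$ is replaced by another function satisfying \eqref{normalization}, so that $e_0$ becomes $\hat e_0$. Then $\E\,e^{2i\re X}$ changes by at most a constant times
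$$
K^{-1/2}+\Bigl|\sum_x\bigl(e_0(x)-\hat e_0(x)\bigr)\Bigr|+N^{-1/2}\sum_x|x|\bigl(e_0(x)+\hat e_0(x)\bigr).
$$
For $\Phi$ in \eqref{sources}, $\sum_xe_0(x)\to1$ in probability, and $\E\sum_x|x|e_0(x)\asymp t^{1/4}=o(\sqrt N)$. Conditioning as in the previous proof, we may thus replace $\Phi$ by $\delta_0$ at a cost $o(1)$. By time reversal, we may then replace $\Psi$ by $v^{-1}\sqrt{u/Z}\,\delta_r$, where $u=u_1$. Now \eqref{determinants} and Theorem \ref{MainTheorem} give
$$
\E\exp\Bigl(2i\sqrt u\,\re\frac{U_t(r,0)}{v\sqrt Z}\Bigr)\longrightarrow\E\prod_k\frac1{1+ue^{\gamma\ai_k/D}}.
$$
Borodin and Gorin \cite{BG} proved that for $\vartheta=2C^3>0$ and $u\ge0$,
$$
\E\prod_k\frac1{1+ue^{C\ai_k}}=\E\exp\bigl(-ue^{\vartheta/24}\mathcal Z(\vartheta,0)\bigr).
$$
For $C=\gamma/D$ we have $\vartheta=\kappa^4/D^3$. The law of $U_t(r,0)$ is invariant under rotations of $\C$, so the characteristic functions converge to that of the stated limit.
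\end{proof}

\end{document}
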